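\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathbf d}
\newcommand{\OO}{\mathcal O}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\trunc}[1]{\left[#1\right]_{+}}

\title[Equal degrees in four variables]
{Fr\"oberg's Conjecture for Equal Degrees in Four Variables:\\
Catalecticants and Removable Base Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\"oberg conjectured a formula for the Hilbert series of the quotient
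by general forms. In characteristic zero we prove this formula in four
variables for any number of forms of any one degree $d$. For six forms
it was known for $d\le30$, and for large $d$ outside an interval of
grades of length proportional to $d$. For an arbitrary number of forms
it was known for $d\le9$. In $n$ variables, we show that general forms
of arbitrary degrees at least $d$ have the predicted Hilbert function in
every grade $q\le2d-n/2$. This gives the full conjecture for more than
$2^{n-1}$ forms of the same sufficiently large degree. The proofs use
no computer calculation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

According to Fr\"oberg's conjecture, general forms satisfy only their
Koszul relations until the ideal they generate contains every form.
This is a theorem in two and three variables
\cite{Froberg1985,Anick1986} and for at most $n+1$ forms in $n$
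variables \cite{Stanley1980,Watanabe1987}. The first case beyond these
is that of six forms in four variables.

Wang~\cite[Theorem~1]{Wang2026} studied this case through an explicit
ideal $I(d)$, generated by five $d$th powers of linear forms and one
product of two powers. That theorem shows that six general forms of
degree $d$ have the predicted series for $d\le30$. For every
$\varepsilon>0$ and all large $d$, it gives the predicted Hilbert
function in the grades $q$ outside the window
\[
 (11/5-\varepsilon)d<q<(73/32+\varepsilon)d .
\]
The window contains the grade in which the quotient should vanish.
For general forms, we remove the window, the restriction on $d$, and
the restriction to six generators.

\subsection*{Conventions}
The field $k$ has characteristic zero. Our statements concern generic
ranks of matrices defined over $\mathbb Q$, so in the proofs we take
$k$ algebraically closed. Put $S=k[x_1,\ldots,x_n]$ and
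$N(j)=\dim S_j$, with $N(j)=0$ for $j<0$. Degree sequences
$\dd=(d_1,\ldots,d_r)$ are arranged in nondecreasing order. For a grade
$q$ we write
\[
 d=d_1,\qquad a_i=q-d_i,\qquad
 h(\dd,q)=\min_{f_i\in S_{d_i}}\dim\bigl(S/(f_1,\ldots,f_r)\bigr)_q .
\]
General forms attain this minimum. The \emph{predicted series} is
\begin{equation}\label{eq:predicted}
 \trunc{\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^n}},
\end{equation}
where the brackets delete all terms from the first nonpositive
coefficient on. By Fr\"oberg's inequality~\cite{Froberg1985}, if
$\sum_qh(\dd,q)t^q$ differs from~\eqref{eq:predicted}, then it is the
larger series at the first difference.

\subsection{Equal degrees in four variables}

\begin{maintheorem}\label{thm:four}
For all integers $d\ge1$ and $r\ge1$, the quotient of
$k[x_1,x_2,x_3,x_4]$ by $r$ general forms of degree $d$ has Hilbert series
\[
 \trunc{\frac{(1-t^d)^r}{(1-t)^4}} .
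\]
For $r\le7$, general forms in four variables also have the predicted
series whenever their degrees differ by at most one.
\end{maintheorem}

This settles the equal-degree problem listed as open in~\cite{Wang2026}.
The theorem concerns general forms. It yields integral witnesses in
every degree (Remark~\ref{rem:explicit}), but it does not decide whether
the particular ideal $I(d)$ is always one.

The hardest cases are $r=6$ and $r=7$, where Koszul relations can appear
before the quotient vanishes. We make the forms pass through $s$ common
points. One degeneration along a plane shows that they then generate
the ideal of these points in grade $q$. A second degeneration bounds the
relations whose coefficients vanish at the points. Finally we deform
the base points away. Since the points play symmetric roles, each
removal cancels one relation, until either the points or the relations
that they detect are used up. Neither degeneration has to balance
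exactly.

\subsection{Grades below the first Koszul relation}
The other ingredient holds in any number of variables and for unequal
degrees.

\begin{maintheorem}\label{thm:low}
Let $n\ge2$, and let $d_1,\ldots,d_r$ be positive integers with
minimum $d$. Then
\[
 h(\dd,q)=\max\Bigl\{0,\ N(q)-\sum_{i=1}^rN(q-d_i)\Bigr\}
 \qquad\text{for every }q\le2d-\frac n2 .
\]
In particular, put $e=\lceil n/2\rceil$. If $d\ge e$ and
$rN(d-e)\ge N(2d-e)$, then $r$ general forms of degree $d$ have the
predicted series. For fixed $n$ and all sufficiently large $d$, this
applies to every $r>2^{n-1}$.
\end{maintheorem}

The proof counts the linear functionals that annihilate the ideal in
grade $q$. They lie in a rank locus of a catalecticant matrix, whose
tangent space is controlled by a product of two spaces of forms. We
bound that product by an inequality of Brunn--Minkowski type.

\subsection{Related work}
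For forms of equal degree $d$, the conjecture in grade $d+1$ is due to
Hochster and Laksov~\cite{HL1987}. Criteria for higher grades are given
in~\cite{Aubry1995,MMR2003,Nenashev2017,BC2025}. Boij, Dannetun and
Lundqvist~\cite{BDL2026} settled grade $d+2$ for $d>2$, and all grades
through $2d-1$ when $n$ is large in terms of $d$. Their dimension count
in grade $d+a$ assumes $N(d+a)\ge N(a)^2$, which for fixed $n$ forces
$a=O(\sqrt d)$. Theorem~\ref{thm:low} reaches $a\le d-n/2$. It does not
contain their results when $n$ is large compared with $d$. In four
variables, the work of Nicklasson~\cite{Nicklasson2017} and the
certificates of~\cite[Appendix~A]{Wang2026} completed the cases $d\le9$.
The asymptotic ranges in~\cite{Wang2026} come from computed ranks and
the Frobenius dilation of Dinh and Ha~\cite{DinhHa2026}.

Our methods draw on several earlier ideas. The incidence variety in
Section~\ref{sec:low} is dual to the one in~\cite{HL1987,BDL2026}, which
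parametrizes relations. Tangent spaces to catalecticant loci are
described by Iarrobino and Kanev~\cite{IK1999}. The product inequality
combines a discrete form of Knothe's coupling~\cite{Knothe1957} with
the sorting of monomials in~\cite[Chapter~14]{Sturmfels1996}. The
degenerations are variants of the Horace method
\cite{Hirschowitz1985,AH2000}; linear factors are also inserted one at
a time in~\cite{Wang2026}. The removal of base points uses Rado's
theorem~\cite{Rado1942}, in the spirit of Lov\'asz's work on spaces
spanned by matrices of rank one~\cite{Lovasz1989}. The accompanying
symmetry argument resembles those in~\cite{Nenashev2017,BC2025}. Ideals
generated by forms through general points were studied by Gesmundo,
Kayser and Telen~\cite{GKT2023}.

\subsection{Organization}
Section~\ref{sec:low} proves Theorem~\ref{thm:low}.
Section~\ref{sec:remove} explains how to remove base points, and
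Section~\ref{sec:degenerations} constructs the two degenerations.
Section~\ref{sec:induction} combines them to prove
Theorem~\ref{thm:four}. Section~\ref{sec:open} states what remains open.

\section{Products of subspaces and catalecticants}\label{sec:low}

For a subspace $U\subseteq S_a$ put $\dens U=\dim U/N(a)$. The product
of two subspaces means the span of the products of their elements.

\begin{lemma}\label{lem:product}
Let $U\subseteq S_a$ be a subspace. Then $\dens(US_1)\ge\dens U$, and
\[
 \dens(U^2S_e)\ge\dens U\qquad\text{for every integer }e\ge n/2 .
\]
\end{lemma}

\begin{proof}
For a monomial $u$ and $0\le j<n$, let $t_j(u)$ be its degree in
$x_{j+1},\ldots,x_n$. These \emph{tails} identify the monomials of
degree $a$ with the integer sequences $a=t_0\ge\cdots\ge t_{n-1}\ge0$.
Let $A$ be the set of initial monomials of $U$ in general coordinates.
Then $|A|=\dim U$, and $A$ is strongly stable
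\cite[Section~15.9]{Eisenbud1995}. That is, if $u\in A$ and a monomial
$u'$ of degree $a$ has $t_j(u')\le t_j(u)$ for all $j$, then $u'\in A$.
Since initial monomials multiply, we may replace $U$ by the span of $A$.

Let each $u\in A$ give to $x_iu$ a weight equal to the exponent of $x_i$
in $x_iu$. Each $u$ gives $a+n$ in total, and each monomial of degree
$a+1$ receives at most $a+1$. As $N(a+1)/N(a)=(a+n)/(a+1)$, the first
assertion follows.

For the second, we construct a pair of random monomials $u,v$,
uniformly distributed in degrees $a$ and $2a+e$ respectively, such that
\begin{equation}\label{eq:coupling}
 t_j(v)\le2t_j(u)+e\qquad(0\le j<n).
\end{equation}
For $1\le m\le n-1$ the ratio
\[
 \binom{2y+e+m}{m}\Big/\binom{y+m}{m}=\prod_{i=1}^m\frac{2y+e+i}{y+i}
\]
is nonincreasing in $y\ge0$. Indeed, $e\ge(m+1)/2$, and two applications
of the convexity of $1/y$ give
\[
 \sum_{i=1}^m\frac2{2y+e+i}
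 \le\frac12\Bigl(\frac m{y+e}+\sum_{i=1}^m\frac1{y+i}\Bigr)
 \le\sum_{i=1}^m\frac1{y+i}.
\]
Choose the tails successively. Suppose that $t_{j-1}(u)=\alpha$ and
$t_{j-1}(v)=\beta\le2\alpha+e$, and put $m=n-j$. For an integer
$0\le y\le\alpha$, the conditional distributions required by uniformity
satisfy
\[
 \Pr\bigl(t_j(v)\le2y+e\bigr)
 =\min\Biggl\{1,\frac{\binom{2y+e+m}m}{\binom{\beta+m}m}\Biggr\}
 \ge\frac{\binom{2y+e+m}m}{\binom{2\alpha+e+m}m}
 \ge\frac{\binom{y+m}m}{\binom{\alpha+m}m}
 =\Pr\bigl(t_j(u)\le y\bigr).
\]
Taking the same random quantile of both distributions gives
\eqref{eq:coupling}.

Put $c_j=\max\{0,t_j(v)-e\}$. The sequences $\lfloor c_j/2\rfloor$,
$\lceil c_j/2\rceil$ and $\min\{t_j(v),e\}$ are the tails of three
monomials of degrees $a,a,e$ with product $v$. If $u\in A$, the first
two lie in $A$ by~\eqref{eq:coupling}. Thus $u\in A$ implies
$v\in U^2S_e$. Comparing probabilities proves the assertion.
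\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
We may assume $q\ge d$ and discard the forms of degree greater than $q$.
Put $h=h(\dd,q)$ and $\nu=N(q)-\sum_iN(a_i)$. Counting multiples of the
generators gives $h\ge\nu$. We assume $h>0$ and show that $h\le\nu$.

For $\phi\in S_q^*$ and $0\le j\le q$, set
\[
 I_j=\{g\in S_j:\phi(gS_{q-j})=0\},\qquad H(j)=N(j)-\dim I_j .
\]
The number $H(j)=H(q-j)$ is the rank of the pairing
$(g,g')\mapsto\phi(gg')$ on $S_j\times S_{q-j}$, and
$S_1I_j\subseteq I_{j+1}$ for $j<q$.

Consider the pairs $(F,\phi)$ in which $F=(f_1,\ldots,f_r)$ attains $h$
and $f_i\in I_{d_i}$ for all $i$. They form a vector bundle of rank $h$
over an open set of tuples. Restrict to the dense open subset of this
bundle on which $H$ is constant, and let $Y$ be the closure of its image
in $S_q^*$. The fibers over $Y$ have dimension at most
$\sum_i(N(d_i)-H(a_i))$. Hence
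\begin{equation}\label{eq:Ylower}
 \dim Y\ge h+\sum_iH(a_i).
\end{equation}

Put $a=q-d$ and $\theta=H(a)/N(a)\in[0,1]$. On $Y$ the pairing on
$S_a\times S_d$ has rank at most $H(a)$, with equality at a general point
$\phi$. A tangent vector to a determinantal variety, at a point of
maximal rank, vanishes on the product of the left and right kernels.
Thus the tangent space to $Y$ at $\phi$ annihilates $I_aI_d$. This space
contains $I_a^2S_{d-a}$, and $d-a=2d-q\ge n/2$.
Lemma~\ref{lem:product} gives
\[
 \dim Y\le N(q)-\dim I_aI_d\le\theta N(q).
\]
Since $a_i\le a$, the first part of that lemma gives
$H(a_i)\ge\theta N(a_i)$. By~\eqref{eq:Ylower}, we obtain
$0<h\le\theta\nu$, and therefore $h\le\nu$.

Once the quotient vanishes, it vanishes in every later grade. The
formula thus agrees with~\eqref{eq:predicted} in its range, and gives
the whole series if its value at $q=2d-\lceil n/2\rceil$ is zero.
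Finally, $N(2d-e)/N(d-e)$ tends to $2^{n-1}$ as $d\to\infty$.
\end{proof}

\section{Removing base points}\label{sec:remove}

We need the following construction both for forms and for pairs of
forms. Let $T$ be a standard graded polynomial ring and $E$ a graded
free $T$-module of finite rank. A \emph{point} of $E$ is a pair
$p=(c,\xi)$, where $c$ is a nonzero point of the affine space of $T$ and
$\xi$ is a linear functional on the fiber of $E$ at $c$. For $f\in E$
and $g\in T$ put $f(p)=\xi(f(c))$ and $g(p)=g(c)$. An ordered set $Z$ of
points is \emph{independent} if evaluation $E_d\to k^Z$ is onto. Then
$E_j\to k^Z$ is onto for every $j\ge d$.

Fix $\dd$ and $q\ge d$. For $F=(f_1,\ldots,f_r)$ with $f_i\in E_{d_i}$,
put
\[
 \mu_F:\bigoplus_iT_{a_i}\longrightarrow E_q,\quad
 (g_i)\longmapsto\sum_ig_if_i,
 \qquad \nu_E=\dim E_q-\sum_i\dim T_{a_i}.
\]
Let $\mathcal X_s$ consist of the pairs $(Z,F)$, where $Z$ is an
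independent ordered set of $s$ points and every $f_i$ vanishes on $Z$.
If nonempty, it is a vector bundle over an open subset of an affine
space, so it is irreducible. Define
\begin{align*}
 h_E^s&=\min_{\mathcal X_s}\ \bigl(\dim\coker\mu_F-s\bigr),\\
 z_E^s&=\min_{\mathcal X_s}\
 \dim\{g\in\ker\mu_F:g_i(p)=0\text{ for all $i$ and all }p\in Z\}.
\end{align*}
Both minima are nonnegative, are attained on dense open sets, and are
unchanged by field extension. For $E=T=S$ we have $h_S^0=h(\dd,q)$.

We use Rado's theorem~\cite{Rado1942} in the following form. If any $i$
members of a finite family of subspaces span a space of dimension at
least $i$, for every $i$, then one can choose linearly independent
vectors, one from each subspace.

\begin{proposition}\label{prop:remove}
If $\mathcal X_s$ is nonempty and $0\le s_0\le s$, then
\[
 h_E^{s_0}\le\max\{h_E^s,\ \nu_E-s_0+z_E^s\}.
\]
\end{proposition}

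\begin{proof}
Take a general $(Z,F)\in\mathcal X_s$ and put $G=\ker\mu_F$, so that
$\dim G=h_E^s+s-\nu_E$. For $p\in Z$ let $L_p\subseteq G^*$ be the span
of the functionals $g\mapsto g_i(p)$. Permutations of $Z$ act on the
irreducible variety $\mathcal X_s$. Hence the dimension of a sum of $i$
of the spaces $L_p$ depends only on $i$; call it $\rho(i)$. We have
$\rho(s)=\dim G-z_E^s$. If $\rho(i)=\rho(i+1)$, then a sum of $i$ of the
spaces contains all the others, so $\rho(i)=\rho(s)$. It follows that
\[
 \rho(i)\ge\min\{i,\rho(s)\}\qquad(0\le i\le s).
\]

Choose $Y\subseteq Z$ of size $y=\min\{s-s_0,\rho(s)\}$. Rado's theorem
gives linearly independent functionals $l_p(g)=\sum_i\alpha_{ip}g_i(p)$
on $G$, one for each $p\in Y$. Since $Z$ is independent, there are
$v_i\in E_{d_i}$ with $v_i(p)=\alpha_{ip}$ on $Y$ and $v_i(p)=0$ on
$Z\setminus Y$. For $V=(v_i)$ we have $\mu_V(g)(p)=l_p(g)$ on $Y$,
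whereas the image of $\mu_F$ vanishes on $Y$. Thus $\mu_V$ induces a map
$G\to\coker\mu_F$ of rank at least $y$. Consequently
\[
 \rank\mu_{F+tV}\ge\rank\mu_F+y\qquad\text{for general }t\in k.
\]
The tuple $F+tV$ still vanishes at $s_0$ of the points. Therefore
$h_E^{s_0}\le h_E^s+s-y-s_0$, which is the stated maximum.
\end{proof}

The numbers $h_E^s$ and $z_E^s$ may be estimated at different points of
$\mathcal X_s$. This allows us to use a separate degeneration for each.

\section{Two degenerations along a plane}\label{sec:degenerations}

From now on $n=4$. Write $P=k[x_1,x_2,x_3]$, $w=x_4$ and
$M(j)=\dim P_j$. A bar denotes reduction modulo $w$. In this section
$1\le d=d_1\le\cdots\le d_r\le d+1$ and $q\ge2d-1$. Put
\[
 \dd'=(d_1-1,d_2-1,\ldots,d_r-1),\qquad
 \dd''=(d_1,d_2-1,\ldots,d_r-1),
\]
reordered if necessary. A sequence containing $0$ has $h=0$. Let
$m(j)=M(j)-M(j-d)$ be the Hilbert function of a plane curve of degree
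$d$, and define
\[
 \delta_1=M(q)+M(q-1)-\sum_{i\ge1}M(a_i),\qquad
 \delta_2=m(q)+m(q-1)-\sum_{i\ge2}m(a_i).
\]
Let $E=P\oplus P(-1)$, regarded as a $P$-module. Then $\nu_E=\delta_1$.

Both degenerations use one construction. Take vectors $c_p\in k^3$,
$1\le p\le s$, which impose independent conditions on $P_d$, and scalars
$\zeta_p$. Let $f_i'\in S_{d_i-1}$ and $u_i\in P_{d_i}$ satisfy
\begin{equation}\label{eq:vanish}
 u_i(c_p)+\zeta_p\bar f_i'(c_p)=0\qquad(1\le p\le s).
\end{equation}
This says that $(u_i,\bar f_i')\in E_{d_i}$ vanishes at the points
$(c_p,(1,\zeta_p))$ of $E$. These equations can be solved for $u_i$
whatever $f_i'$ is, so they place no restriction on $f_i'$.
Given lifts $c_p(t)\in k[[t]]^3$ of the $c_p$, evaluation
$P_{d_i}[[t]]\to k[[t]]^s$ is onto. We can therefore lift $u_i$ to
$u_i(t)$ in such a way that
\begin{equation}\label{eq:family}
 f_i=t\,u_i(t)+wf_i'
 \quad\text{vanishes at the points}\quad(c_p(t),t\zeta_p).
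\end{equation}
Over $k((t))$ these $s$ points impose independent conditions on $S_d$.

\subsection{Generating the ideal of the points}
The next lemma is a standard consequence of duality; compare the planar
results of~\cite{GKT2023}.

\begin{lemma}\label{lem:three}
Let $e\ge0$ and let $W$ be a set of $M(e-1)$ general points of
$\mathbb P^2$. Three general forms in $I_W$ of degrees $e_1,e_2,e_3\ge e$
generate $(I_W)_j$ for every $j\ge e_1+e_2+e_3-e-2$.
\end{lemma}

\begin{proof}
Both $H^0$ and $H^1$ of $\mathcal I_W(e-1)$ vanish. Thus $\mathcal I_W$
is $e$-regular, and each $\mathcal I_W(e_i)$ is globally generated. The
three forms have no common zero outside $W$ and generate the maximal
ideal at each point of $W$. We obtain an exact sequence
\[
 0\longrightarrow\mathcal K\longrightarrow\bigoplus_{i=1}^3\OO(-e_i)
 \longrightarrow\mathcal I_W\longrightarrow0 .
\]
The sheaf $\mathcal K$ is locally free of rank two, and
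$\mathcal K^*\simeq\mathcal K(\sigma)$ with $\sigma=e_1+e_2+e_3$. The
quotient of $(I_W)_j$ by the multiples of the three forms is
$H^1(\mathcal K(j))$. Its Serre dual is $H^1(\mathcal K(\sigma-3-j))$,
a quotient of $(I_W)_{\sigma-3-j}$. This is zero when
$\sigma-3-j\le e-1$.
\end{proof}

\begin{proposition}\label{prop:first}
Let $r\ge6$, and assume the following two conditions.
\begin{enumerate}
\item Either $q\ge2d$, or $q=2d-1$ and $d_4=d$.
\item Either $M(a_3)\le d^2$, or $q=6$ and
$(d_1,d_2,d_3,d_4)=(3,3,3,4)$.
\end{enumerate}
Then for $0\le s\le\min\{d^2,M(d)\}$ one has
\[
 h_S^s\le h(\dd',q-2)+\max\{0,\delta_1-s\}.
\]
\end{proposition}

\begin{proof}
We first show that $h_E^{d^2}=z_E^{d^2}=0$. Take general sets $W_0,W_1$
of $M(d-1)$ and $M(d-2)$ points of the plane. Attach the functional
$(1,0)$ to the points of $W_0$ and $(0,1)$ to those of $W_1$. This gives
$M(d-1)+M(d-2)=d^2$ independent points of $E$. Take the first three
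members of $F$ general in $I_{W_0}\oplus0$, the next three general in
$0\oplus I_{W_1}$, and the rest zero. Condition~(1) gives
\[
 q\ge d_1+d_2+d_3-d-2,\qquad q\ge d_4+d_5+d_6-d-3 .
\]
By Lemma~\ref{lem:three}, with $e=d$ and $e=d-1$, the image of $\mu_F$ is
$(I_{W_0})_q\oplus(I_{W_1})_{q-1}$. Hence $h_E^{d^2}=0$.

Now let $(Z,F)$ be general, with $|Z|=d^2$. Then $f_1,f_2$ are linearly
independent over $P$. This is an open condition, and for the special
points above it is met by taking $f_1$ and $f_2$ in different summands.
Let $g$ be a relation vanishing on $Z$. If $M(a_3)\le d^2$, then $g_i=0$
for $i\ge3$, and so $g=0$. In the other case of~(2), we have $g_i=0$ for
$i\ge4$, and $g_1,g_2,g_3$ are scalar multiples of the cubic through
nine general points. But $f_1,f_2,f_3$ are general in a space of
dimension $16-9=7$, so again $g=0$. Thus $z_E^{d^2}=0$, and
Proposition~\ref{prop:remove} yields
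\begin{equation}\label{eq:slab}
 h_E^s\le\max\{0,\delta_1-s\}.
\end{equation}

Choose general data $(c_p,\zeta_p,f_i',u_i)$ subject to
\eqref{eq:vanish}. These data form an irreducible variety. It maps onto
the space of tuples $(f_i')$ and, up to scaling the functionals,
dominates the variety $\mathcal X_s$ for $E$. Thus the $f_i'$ attain
$h(\dd',q-2)$, and the pairs $(u_i,\bar f_i')$ attain $h_E^s$. Form the
tuple~\eqref{eq:family} with $c_p(t)=c_p$, and write
\[
 S_q=P_q\oplus wP_{q-1}\oplus w^2S_{q-2},\qquad
 g_i=\gamma_i+wg_i'\quad(\gamma_i\in P_{a_i}).
\]
The first component of $\sum_ig_if_i$ is $t\sum_i\gamma_iu_i(t)$.
Divide this component by $t$ and then set $t=0$. The rank does not
increase, and the map becomes
\[
 (\gamma,g')\longmapsto
 \Bigl(\sum_i\gamma_iu_i,\ \sum_i\gamma_i\bar f_i',\
 \sum_ig_i'f_i'+\Lambda(\gamma)\Bigr)
\]
for a linear map $\Lambda$. This map is block triangular, so its
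cokernel has dimension at most $(h_E^s+s)+h(\dd',q-2)$.
Now apply~\eqref{eq:slab}.
\end{proof}

\subsection{Relations that vanish at the points}
The second degeneration keeps $f_1$ fixed. The role of the plane is
then played by a plane curve.

\begin{lemma}\label{lem:curve}
Let $r\in\{6,7\}$, $d\ge2$, $4a_2\le5d-2$ and $4a_3\le5d-3$. Put
$s=\min\{d^2,d(d+3)/2\}$. Let $D$ be a smooth plane curve of degree $d$,
with coordinate ring $B$. Choose general data subject to
\eqref{eq:vanish} for $2\le i\le r$, with the $c_p$ in the cone over $D$.
If $g_i\in B_{a_i}$ vanish at all the $c_p$ and
\[
 \sum_{i\ge2}g_iu_i=\sum_{i\ge2}g_i\bar f_i'=0\quad\text{in }B,
\]
then every $g_i$ is zero.
\end{lemma}

\begin{proof}
We have $B_j=H^0(\OO_D(j))$ and
\begin{equation}\label{eq:curve}
 \dim B_j=m(j)=dj-\tfrac12d(d-3)\qquad(j\ge d-2).
\end{equation}
Since $s\le m(d)$, general $c_p$ are independent on $P_d$. Suppose first
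that $a_3\le d$. Then $m(a_3)\le s$: for $d\ge3$ we have $s=m(d)$, and
for $d=2$ we have $a_3\le1$ and $s=4$. So $g_i=0$ for $i\ge3$. As $B$ is
a domain, $g_2=0$ as well.

Suppose now that $a_3>d$. Then $d\ge7$ and $s=m(d)$. Write $a_2=d+e$,
where $1\le e\le(d-2)/4$. Consider the pairs consisting of $s$
independent points of $E$ lying over $D$ and of elements of $E_{d_i}$,
$2\le i\le r$, vanishing at them. These pairs form an irreducible
variety, which our data dominate up to scaling the functionals. The
conclusion is an open condition on this variety, so one example
suffices.

Take general subsets $Z_0,Z_1,Y$ of $D$ with
\[
 |Z_1|=\lfloor d(d+1)/4\rfloor,\qquad |Z_0|=s-|Z_1|,\qquad |Y|=ed .
\]
Attach $(1,0)$ to the points of $Z_0$ and $(0,1)$ to those of $Z_1$.
For $\epsilon=0,1$, formula~\eqref{eq:curve} and the bound
$ed\le d(d-2)/4$ give
\[
 |Z_\epsilon|\ge d^2/4,\qquad |Y|+|Z_\epsilon|\le m(d-\epsilon)-2 .
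\]
In particular the $s$ points of $E$ are independent. By the general
position theorem~\cite[Chapter~III, \S1]{ACGH1985}, at most $l-1$ general
points of a smooth nondegenerate curve in $\mathbb P^l$ span a space that
meets the curve only in those points, with reduced intersection. Hence
$L_\epsilon=\OO_D(d-\epsilon)(-Y-Z_\epsilon)$ has no base points. Choose
sections $v_{\epsilon1},v_{\epsilon2}$ of $L_\epsilon$ without a common
zero, and regard them as elements of $B_{d-\epsilon}$. Choose also
$v_{\epsilon3}\in B_{d-\epsilon}$ vanishing on $Z_\epsilon$ and nowhere
on $Y$.

We claim that a relation $\sum_{l=1}^3\gamma_lv_{\epsilon l}=0$, with
$\gamma_l\in B_{d+e}$ vanishing on $Z_0\cup Z_1$, is zero. The
coefficient $\gamma_3$ also vanishes on $Y$. It thus vanishes at
$s+ed=m(d+e)$ general points, and is zero. It follows that
$(\gamma_1,\gamma_2)=\eta\,(v_{\epsilon2},-v_{\epsilon1})$ with
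\[
 \eta\in H^0\bigl(\OO_D(e+\epsilon)(Y-Z_{1-\epsilon})\bigr).
\]
Adding a general point to a divisor lowers $h^1$ by one as long as
$h^1$ is positive. Riemann--Roch therefore gives
\begin{align*}
 h^0\bigl(\OO_D(e+\epsilon)(Y)\bigr)
 &=\max\bigl\{M(e+\epsilon),\ (2e+\epsilon)d-\tfrac12d(d-3)\bigr\}\\
 &\le\max\Bigl\{\frac{(d+6)(d+10)}{32},\ \frac{3d}2\Bigr\}\le\frac{d^2}4 .
\end{align*}
The general points of $Z_{1-\epsilon}$ force $\eta=0$, proving the claim.

Let $V_2,\ldots,V_r$ be distinct members of the six pairs $(v_{0l},0)$
and $(0,v_{1l})$. As the element of $E_{d_i}$ take a lift of
$x_1^{d_i-d}V_i$. A relation $(g_i)$ as in the statement gives
$\sum_i(x_1^{d_i-d_2}g_i)V_i=0$. Its coefficients have degree $d+e$ and
vanish on $Z_0\cup Z_1$, so they are zero by the claim.
\end{proof}

\begin{proposition}\label{prop:second}
Under the numerical hypotheses of Lemma~\ref{lem:curve}, and with the
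same $s$,
\[
 \nu_S+z_S^s\le h(\dd'',q-2)+\delta_2 .
\]
\end{proposition}

\begin{proof}
Take a general $f_1\in S_d$ and put $R=S/(f_1)$. The curve $\bar f_1=0$
is smooth. Choose data on it as in Lemma~\ref{lem:curve}. Since
\eqref{eq:vanish} does not restrict the $f_i'$, the tuple
$(f_1,f_2',\ldots,f_r')$ attains $h(\dd'',q-2)$. By Hensel's lemma there
are lifts $c_p(t)$ with $f_1(c_p(t),t\zeta_p)=0$. Define
$f_2,\ldots,f_r$ by~\eqref{eq:family}.

Let $G$ be the module of tuples $g(t)\in\bigoplus_{i\ge2}R_{a_i}[[t]]$
that vanish at the $s$ points and satisfy $\sum_{i\ge2}g_i(t)f_i=0$ in
$R[[t]]$. A relation among $f_1,\ldots,f_r$ whose last $r-1$ coefficients
are multiples of $f_1$ is determined by these multiples. Hence
\[
 z_S^s\le\sum_{i\ge2}N(a_i-d)+\rank G .
\]
The module $G$ is saturated, so its rank is the dimension of the space
of constant terms $g=g(0)$.

Reduce the relation modulo $w$, divide by $t$, and set $t=0$. This gives
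$\sum\bar g_iu_i=0$ in $B=R/wR$. Setting $t=0$ first and cancelling $w$
gives $\sum g_if_i'=0$ in $R$, and hence $\sum\bar g_i\bar f_i'=0$ in
$B$. Also $\bar g_i(c_p)=0$. Lemma~\ref{lem:curve} shows that
$g_i=wg_i'$. Then $(g_i')$ is a relation among the $f_i'$ in $R_{q-2}$,
so
\[
 \rank G\le h(\dd'',q-2)-\dim R_{q-2}+\sum_{i\ge2}\dim R_{a_i-1}.
\]
To conclude, use
$\nu_S+\sum_{i\ge2}N(a_i-d)=\dim R_q-\sum_{i\ge2}\dim R_{a_i}$ and
$\dim R_j-\dim R_{j-1}=m(j)$.
\end{proof}

\section{The induction in four variables}\label{sec:induction}

Define
\[
 \chi(\dd,q)=N(q)-\sum_iN(q-d_i)+\sum_{i<l}N(q-d_i-d_l),\qquad
 \lambda=8(q+2)-3(d_1+\cdots+d_6).
\]
For $q<3d$, the number $\chi$ is the coefficient of $t^q$ in
\eqref{eq:predicted} before truncation. The definitions give
\begin{equation}\label{eq:chi}
 \chi(\dd,q)=\chi(\dd',q-2)+\delta_1=\chi(\dd'',q-2)+\delta_2 .
\end{equation}

\subsection{Two numerical lemmas}
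In this subsection $r\in\{6,7\}$, $1\le d=d_1\le\cdots\le d_r\le d+1$,
and $q=2d+b$ with $b\ge-1$.

\begin{lemma}\label{lem:range}
If $\lambda\le1$, then
\[
 4b\le d,\qquad 4a_2\le5d-2,\qquad 4a_3\le5d-3,
\]
and condition~\textup{(2)} of Proposition~\ref{prop:first} holds.
If $r=6$ and $\lambda\in\{0,1\}$, then $\chi(\dd,q)\le0$.
\end{lemma}

\begin{proof}
Suppose that exactly $j_0$ of $d_1,\ldots,d_6$ equal $d+1$. Then
$\lambda\le1$ reads $8b\le2d+3j_0-15$. The three inequalities follow
from the table
\[
\begin{array}{c|c|c|c}
 j_0&\text{bound on }4b&a_2&a_3\\ \hline
 5&d&d+b-1&d+b-1\\
 4&d-2&d+b&d+b-1\\
 \le3&d-3&d+b&d+b
\end{array}
\]
For $d\ge5$ we get $M(a_3)\le(5d+1)(5d+5)/32\le d^2$. For $d=1,2,4$ we
get $M(a_3)\le1,3,15$, respectively. For $d=3$, either $a_3\le2$, or
$b=0$ and $j_0=3$. This proves condition~(2).

For the last assertion let $\bar d$ be the mean of the six degrees. Put
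$e_i=d_i-\bar d$ and $x=(q+2)/\bar d=9/4+\lambda/(8\bar d)$. If
$\lambda=1$, then $6\bar d\equiv5\pmod8$, so $6\bar d\ge13$. Thus
$9/4\le x\le7/3$ in both cases. The identity $6N(j)=(j+2)^3-(j+2)$ holds
for $j\ge-3$, and gives
\[
 6\chi=\bar d^{\,3}\,\Gamma(x)+\bar d\,(24-10x)
       -3\bar d\,(7-3x)\sum_ie_i^2-\sum_ie_i^3,
\]
where $\Gamma(x)=x^3-6(x-1)^3+15(x-2)^3$. This cubic, which also governs
the equal-degree estimates in~\cite{Wang2026}, decreases on $[9/4,7/3]$
and has $\Gamma(9/4)=-3/32$. Moreover
$|\sum e_i^3|\le\sum e_i^2\le3/2$. Therefore
\[
 6\chi\le\tfrac32\bar d-\tfrac3{32}\bar d^{\,3}+\tfrac32
 \le\tfrac4{\sqrt3}+\tfrac32<6 .
\]
Since $\chi$ is an integer, $\chi\le0$.
\end{proof}

Let $j$ be the number of degrees equal to $d+1$. Put $\beta=b+1$ and
$\tau=2b+5-j$. Expanding $\delta_1$ gives $\delta_1=\delta(d)$, where
\begin{equation}\label{eq:delta}
 \delta(y)=y^2-(y+\beta)\tau-(r-6)\binom{y+\beta+1}2 .
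\end{equation}
The passage from $(\dd,q)$ to $(\dd',q-2)$ preserves $b$ and $j$, and
hence the polynomial $\delta$.

\begin{lemma}\label{lem:signs}
Assume $\lambda\le1$ and condition~\textup{(1)} of
Proposition~\ref{prop:first}.
\begin{enumerate}
\item If $\delta(d)\le0$, then $\delta(d-1)\le0$.
\item If $\chi(\dd',q-2)<0$, then $d\ge2$,
$\delta_1\le\min\{d^2,d(d+3)/2\}$ and $\delta_2\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $j\le r-1$, and $j\le r-4$ if $b=-1$. Hence $\tau\ge6-r$, and
\eqref{eq:delta} gives $\delta(0)\le0$. As $\delta$ is convex, (1)
follows.

For a sequence with $d_1=0$ one has
$\chi=\sum_{2\le i<l}N(q-d_i-d_l)\ge0$. Iterating~\eqref{eq:chi}
therefore gives
\begin{equation}\label{eq:sum}
 0>\chi(\dd',q-2)\ge\sum_{y=1}^{d-1}\delta(y).
\end{equation}
In particular $d\ge2$. We compute $\delta_2$ from~\eqref{eq:curve},
which applies because every $a_i\ge d-2$.

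If $r=7$, then $\delta_2=d(j-4b-7)\le0$. Since $\tau\ge-1$, we also have
$\delta_1\le d^2-\binom{d+\beta}2\le d(d+1)/2$, which suffices.

If $r=6$, then $\delta_2=\frac12d(d+1-2\tau-2\beta)$, and~\eqref{eq:sum}
gives
\begin{equation}\label{eq:key}
 d(2d-1)<3\tau(d+2\beta).
\end{equation}
If $d\ge2\tau+2\beta$, the right side would be at most
$\frac32(d^2-4\beta^2)\le d(2d-1)$. Hence $d\le2\tau+2\beta-1$, that is,
$\delta_2\le0$. Next, $\delta_1=d^2-(d+\beta)\tau\le d^2$, which is
enough for $d\le3$. For $d\ge4$ the bound $4b\le d$ gives $2\beta\le d$,
so $d+\beta\ge\frac34(d+2\beta)$. By~\eqref{eq:key},
\[
 \delta_1<d^2-\tfrac14d(2d-1)<\tfrac12d(d+3).\qedhere
\]
\end{proof}

\subsection{Six and seven forms}

\begin{proposition}\label{prop:induction}
Let $r\in\{6,7\}$ and $0\le d=d_1\le\cdots\le d_r\le d+1$. For every
integer $q$:
\begin{enumerate}
\item[(a)] $h(\dd,q)\le\max\{0,\chi(\dd,q)\}$;
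\item[(b)] $h(\dd,q)=0$ if $\lambda\ge0$;
\item[(c)] $h(\dd,q)=0$ if $q\ge2d-1$ and $\delta_1\le0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $d_1+\cdots+d_r$, for both values of $r$ together.
Write $h=h(\dd,q)$ and $\chi=\chi(\dd,q)$. If $d=0$, then $h=0$. Let
$d\ge1$. If $q\le2d-2$, Theorem~\ref{thm:low} gives (a), and the
hypotheses of (b) and (c) fail. So assume $q\ge2d-1$.

\emph{Step 1: the case $\lambda\ge2$.}
Keep only the first six forms, and make the fifth and sixth divisible by
$w$. Multiplication by $w$ and restriction to $w=0$ give
\[
 h\le h\bigl((d_1,\ldots,d_4,d_5-1,d_6-1),q-1\bigr)
     +\dim\bigl(P/(\bar f_1,\ldots,\bar f_4)\bigr)_q
\]
for general $f_1,\ldots,f_4$. The new degrees differ by at most one, and
$\lambda$ has dropped by two. The first term is therefore zero by (b).
By the strong Lefschetz property of monomial complete intersections
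\cite{Stanley1980,Watanabe1987}, the second is zero if
$2q\ge d_1+\cdots+d_4-3$. This inequality holds, since for
$\sigma=d_1+\cdots+d_6\ge6$ we have
$2q\ge\frac34\sigma-\frac72\ge\frac23\sigma-3$. Thus $h=0$, and all
three assertions follow.

From now on $\lambda\le1$. For $r=6$, assertion (b) will follow from (a)
and Lemma~\ref{lem:range}. For $r=7$ it follows by induction on
discarding the last form. It remains to prove (a) and (c).

\emph{Step 2: the case $q=2d-1$ and $d_4=d+1$.}
Here $\beta=0$ and $\tau\le6-r$. So $\delta_1>0$ by~\eqref{eq:delta},
and (c) is vacuous. Take $r$ general forms of degree $d$, and multiply
the $i$th by $w$ whenever $d_i=d+1$. At most three forms are unchanged.
They restrict to a regular sequence in $P$, which has no relation in
grade $2d-1$. In any relation of grade $2d-1$ in $S$, their coefficients
are thus divisible by $w$. Division by $w$ gives a relation of grade
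$2d-2$ among the $r$ general forms. It is zero by
Theorem~\ref{thm:low}, because $N(2d-2)=8N(d-2)+d$. Hence $h=\chi$.

\emph{Step 3: the remaining cases.}
Both conditions of Proposition~\ref{prop:first} now hold. Write
$h',\chi'$ for the values at $(\dd',q-2)$ and $h'',\chi''$ for those at
$(\dd'',q-2)$. The induction hypothesis applies to both sequences.
Proposition~\ref{prop:first} with $s=0$ gives
\[
 h\le h'+\max\{0,\delta_1\}.
\]
If $\delta_1\le0$, then $h'=0$ by Lemma~\ref{lem:signs}(1) and the
inductive assertion (c). Thus $h=0$, which proves (c), and also (a) in
this case. If $\delta_1>0$ and $\chi'\ge0$, then
$h\le\chi'+\delta_1=\chi$.

Suppose finally that $\delta_1>0$ and $\chi'<0$. Then $h'=0$. Put
$s=\min\{d^2,d(d+3)/2\}$. By Lemma~\ref{lem:signs}(2), we have $d\ge2$,
$\delta_1\le s$ and $\delta_2\le0$. Proposition~\ref{prop:first} gives
$h_S^s=0$. By Lemma~\ref{lem:range}, Proposition~\ref{prop:second}
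applies as well. Together with~\eqref{eq:chi} it gives
\[
 \nu_S+z_S^s\le h''+\delta_2\le\max\{0,\chi''\}+\delta_2
 =\max\{\delta_2,\chi\}\le\max\{0,\chi\}.
\]
Proposition~\ref{prop:remove}, with $s_0=0$, now proves (a).
\end{proof}

\subsection{Any number of forms}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The cases $r\le5$ are classical~\cite{Stanley1980,Watanabe1987}.

Let $r\in\{6,7\}$, with degrees differing by at most one. Suppose that
the generic series first differs from~\eqref{eq:predicted} in grade $q$.
By Fr\"oberg's inequality, $h(\dd,q)$ exceeds the predicted coefficient,
and so is positive. All earlier coefficients of both series are then
positive. Proposition~\ref{prop:induction}(b) gives $\lambda<0$, whence
$q<3d$. The predicted coefficient is therefore $\max\{0,\chi(\dd,q)\}$.
This contradicts Proposition~\ref{prop:induction}(a).

Let $r\ge8$, with all degrees equal to $d$. Theorem~\ref{thm:low} covers
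the grades $q\le2d-2$. For $q=2d-1$ we have $M(a_3)=M(d-1)\le d^2$ and
$\delta_1=4d^2-r\binom{d+1}2<0$. Proposition~\ref{prop:first} gives
$h(\dd,2d-1)\le h(\dd',2d-3)$. By induction on $d$ the quotient vanishes
in grade $2d-1$; compare~\cite{FOS2012}. In particular
$N(2d-1)\le rN(d-1)$, so the predicted series also vanishes from this
grade on.
\end{proof}

\begin{remark}\label{rem:explicit}
A Kronecker substitution turns the theorem into a formula for integral
witnesses, though with enormous coefficients. Let $r\ge6$ and
$L=N(3d)+1$. Number the $rN(d)$ coefficients of the forms by
$i=0,1,\ldots$, and give the $i$th the value $(L!)^{L^i}$. A nonzero
minor of the generic map $\mu_F$ in a grade $q\le3d$ is an integer
polynomial of degree less than $L$. The absolute values of its
coefficients sum to at most $(L-1)!$. Substituting $y^{L^i}$ for the
$i$th variable gives a nonzero polynomial in $y$, whose roots have
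absolute value at most $(L-1)!$. It does not vanish at $y=L!$. Since
the generic quotient is zero in grade $3d$, these forms have the
predicted series.
\end{remark}

\section{Open problems}\label{sec:open}

\subsection*{Products of linear forms}
The deformations in Sections~\ref{sec:remove} and
\ref{sec:degenerations} do not preserve factorizations. We therefore
leave open Wang's question whether $I(d)$ has the predicted series for
every $d$. By Theorem~\ref{thm:four}, any failure would come from the
special shape of its generators.

\subsection*{Arbitrary degrees in four variables}
Theorem~\ref{thm:low} and Proposition~\ref{prop:remove} allow any degree
sequence. The assumption that the degrees are nearly equal enters
through the two degenerations and the numerical lemmas. Do suitable
degenerations exist for every sequence in the grades $q\ge2d_1-1$?

\subsection*{The last grades before a Koszul relation}
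Does the formula of Theorem~\ref{thm:low} hold through grade $2d-1$?
In bounding $I_aI_d$, we used only the inclusion
$I_d\supseteq I_aS_{d-a}$. The spaces $I_a$ and $I_d$ also have equal
codimension. It would suffice to prove $\dens(UW)\ge\dens U$ for
subspaces $U\subseteq S_a$ and $W\subseteq S_d$ of equal codimension
with $a<d$ and $US_{d-a}\subseteq W$.

\end{document}
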